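# The Grassmannian splits into $q$-Steiner systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Braun and Wassermann found the first nontrivial $q$-Steiner system, an $S_2[2,3,13]$. Keevash, Sah and Sawhney later proved that an $S_q[t,k,n]$ exists for every large admissible $n$. We prove that, for every large admissible $n$, the set of *all* $k$-subspaces of $\mathbb F_q^n$ can be partitioned into such systems. These can be partitioned further into systems of smaller strength whenever divisibility permits. In large dimension this gives the $q$-analogue of Baranyai's theorem and answers the resolvability and Baranyai-type questions of Keevash, Sah and Sawhney. It also determines all parameters of simple subspace designs and of large sets in large dimension.

## 1. Introduction

Let $\mathrm{Gr}(n,k)$ be the set of $k$-subspaces of $\mathbb F_q^n$, and write $[n,k]=|\mathrm{Gr}(n,k)|$. For $1\le t<k$, a *$t$-$(n,k,\lambda)_q$ design* is a subset of $\mathrm{Gr}(n,k)$ such that every $t$-subspace lies in exactly $\lambda$ of its members. Thus all designs here are simple. For $\lambda=1$ the design is a *$q$-Steiner system* $S_q[t,k,n]$, and an $S_q[1,k,n]$ is a *spread*. A *large set* is a partition of $\mathrm{Gr}(n,k)$ into designs with equal parameters.

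Given $q,n,k$, call $(t,\lambda)$ *admissible* if the standard necessary conditions hold:
$$[k-i,t-i]\ \text{ divides }\ \lambda\,[n-i,t-i]\qquad(0\le i<t).$$

### Previous results

Braun and Wassermann [1] constructed $S_2[2,3,13]$ by computer; see also [2]. The best general existence theorem is the following.

**Theorem A** (Keevash, Sah and Sawhney [3, Theorem 1.4]). *If $n\ge n_0(q,k,\lambda)$ and $(t,\lambda)$ is admissible, then a $t$-$(n,k,\lambda)_q$ design exists.*

In Section 2 of [3] they ask whether, for large suitably divisible $n$, there is an $S_2[2,3,n]$ that splits into spreads. They also ask whether $\mathrm{Gr}(n,k)$ can be split into systems $S_q[k-1,k,n]$, each of these into systems $S_q[k-2,k,n]$, and so on down to spreads. The analogous results for sets are due to Baranyai [4] and Keevash [5].

For subspaces, even large sets of spreads, called *parallelisms*, are a long-standing problem (see [6]). For $k=2$ they are known when $n$ is a power of two [7], and when $n$ is even and $q\in\{2,3,4,8,16\}$ [8, 9]. Infinite series of large sets with $t=2$ are known with few classes and large $\lambda$ [6, 10]. To my knowledge, no infinite family of parallelisms with $n>k\ge3$ was known, nor any large set of $q$-Steiner systems with $n>k>t\ge2$.

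### New results

**Theorem 1.** *For every prime power $q$ and integers $k\ge2$, $\ell\ge1$, there is $n_0$ such that the following holds for $n\ge n_0$. Let $r\ge1$, let $k=t_0>t_1>\dots>t_r\ge1$, let $\lambda_0=1$, and let $\lambda_1,\dots,\lambda_r\in\{1,\dots,\ell\}$. Put $b_j=\lambda_j[n,t_j]/[k,t_j]$. Suppose that $(t_j,\lambda_j)$ is admissible and $b_j\mid b_{j-1}$ for $1\le j\le r$.*

*Then there are partitions $\mathcal P_1,\dots,\mathcal P_r$ of $\mathrm{Gr}(n,k)$, each refining the preceding one, such that every class of $\mathcal P_j$ is a $t_j$-$(n,k,\lambda_j)_q$ design.*

The divisibility hypotheses are necessary, since $b_j$ is the size of a class of $\mathcal P_j$. Put $w_j=t_{j-1}-t_j$. The identity $[n,t][t,s]=[n,s][n-s,t-s]$ gives
$$m_j:=\frac{b_{j-1}}{b_j}=\frac{\lambda_{j-1}\,[n-t_j,w_j]}{\lambda_j\,[k-t_j,w_j]}.\tag{1}$$

**Corollary 2.** *Let $n\ge n_0(q,k)$.*

1. *If $(t,1)$ is admissible, then $\mathrm{Gr}(n,k)$ splits into $[n-t,k-t]$ systems $S_q[t,k,n]$. In particular, a parallelism exists if and only if $k\mid n$.*
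2. *If moreover $s<t$ and $(s,1)$ is admissible, these systems can be chosen so that each splits into systems $S_q[s,k,n]$.*
3. *Nested partitions into $q$-Steiner systems of all strengths $k-1,\dots,1$ exist if and only if $n\equiv k\pmod{\operatorname{lcm}(1,\dots,k)}$.*

*Proof.* When all $\lambda_j=1$, admissibility makes (1) an integer. This proves parts 1 and 2. In part 3, the hypotheses of Theorem 1 amount to $(q^{k-i}-1)\mid(q^{n-i}-1)$ for $0\le i<k$, which is the stated congruence. ∎

**Corollary 3.** *Let $n\ge n_0(q,k)$, a bound independent of $\lambda$. A $t$-$(n,k,\lambda)_q$ design exists if and only if $(t,\lambda)$ is admissible and $\lambda\le[n-t,k-t]$. A large set of them exists if and only if, in addition, $\lambda$ divides $[n-t,k-t]$.*

*Proof.* Necessity is clear. The admissible indices are the multiples of some $\lambda_{\min}\le\prod_i[k-i,t-i]$, and the index $[n-t,k-t]$ of $\mathrm{Gr}(n,k)$ is among them. Apply Theorem 1 with $r=1$ and $\lambda_1=\lambda_{\min}$, and take unions of classes. ∎

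The theorem of [1] gives one $S_2[2,3,13]$, one $S(3,8,2^{13})$, and one code meeting the packing bound. For all large $n\equiv1,3\pmod 6$, Corollary 2 gives the following.

- The $3$-subspaces of $\mathbb F_q^n$ split into systems $S_q[2,3,n]$. If $n\equiv3\pmod6$, each system can be taken to be a union of disjoint spreads.
- Taking all cosets of the blocks, the affine $3$-flats of $\mathbb F_2^n$ split into Steiner systems $S(3,8,2^n)$.
- $\mathrm{Gr}(n,3)$ splits into codes that each attain the packing bound $A_q(n,4,3)=[n,2]/[3,2]$.

The results are asymptotic. We do not compute $n_0$, and claim nothing about small cases such as $n=7$ or $13$.

### Method and quoted tools

We follow the absorption framework of Delcourt and Postle [11] and Keevash [12]. Section 5 adapts the splitting and elimination of [12] and the hinges of [13]. Exchanges over an extension field, and generating a lattice modulo an integer, come from [3]. Section 6 is a form of regularity boosting [14].

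The main new step is in Section 4. The reserve is a union of highly symmetric random *cells*, and an inclusion–exclusion identity shows that its lattice is the sum of the lattices of the cells. This identity is in the spirit of the octahedra of Graver and Jurkat [15].

Theorem A is used only to supply signed designs, whose existence goes back to [16]. Besides Chernoff bounds and the max-flow min-cut theorem, we quote two further results.

**Theorem B** (Kantor [17]). *The square inclusion matrix of $t$-subspaces against $k$-subspaces of $\mathbb F_q^{k+t}$ is nonsingular over $\mathbb Q$.*

**Theorem C** (Ehard, Glock and Joos [18, Theorem 1.2], with $\delta=1/2$). *Let $h\ge2$, let $\xi=1/(100h^2)$, and let $\Delta$ be sufficiently large. Let $G$ be an $h$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\xi^2})$ edges. Consider at most $\exp(\Delta^{\xi^2})$ functions $\omega:E(G)\to\mathbb R_{\ge0}$, each with $\omega(E(G))\ge\Delta^{3/2}\max\omega$. Then some matching $M$ satisfies $\omega(M)=(1\pm\Delta^{-\xi})\,\omega(E(G))/\Delta$ for all of them.*

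## 2. Set-up

Assume the hypotheses of Theorem 1. Implicit constants depend only on $q,k,\ell$, and $n$ is large. All norms are supremum norms. Put $V=\mathbb F_q^n$ and $N=q^n$. Let $C_j$ be a set of $m_j=\Theta(N^{w_j})$ *colours of kind $j$*.

### Boxes

A *box* is a tuple $Z=(W;D_1,\dots,D_r)$ consisting of a finite $\mathbb F_q$-space and $r$ finite sets of colours. Its *rank* is
$$\operatorname{rk}Z=\dim W+\sum_jw_j|D_j|.$$
A box is *small* if its rank is $O(1)$. Inclusion, intersection and sum of sub-boxes are taken componentwise, the sum of colour sets being their union. Thus $\operatorname{rk}(y+z)+\operatorname{rk}(y\cap z)=\operatorname{rk}y+\operatorname{rk}z$. An *embedding* consists of an injective linear map and an injection on each colour set. The ambient box is $\Omega=(V;C_1,\dots,C_r)$.

We name three types of sub-box of a box.

- An *edge* $(B,c_1,\dots,c_r)$ has a $k$-dimensional space and one colour of each kind.
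- A *vertex of level $j$*, for $0\le j\le r$, is written $(T,c_1,\dots,c_j)$. It has a $t_j$-dimensional space, one colour of each kind $1,\dots,j$, and no other colours.
- A *face* is a proper sub-box of a vertex.

**Every vertex has rank $k$**, so faces have rank at most $k-1$. Write $X(Z)$ for the set of vertices of $Z$. Every edge has $h=\sum_{j=0}^r[k,t_j]$ vertices. For a vertex $x$ of an edge $e$, put $e-x=X(e)\setminus\{x\}$. For a family $Q$ of edges, $X(Q)$ is the union of their vertex sets. A set of vertices is *tileable* if it is a disjoint union of sets $X(e)$.

Let $X$ and $E$ be the vertex set and edge set of $\Omega$. Define $\partial:\mathbb R^E\to\mathbb R^X$ by $\partial e=\sum_{x\in X(e)}x$. Put $\Lambda=\partial\mathbb Z^E$, and for $K\subseteq\Omega$ let $\Lambda(K)$ be the subgroup generated by the edges of $K$. Let $\boldsymbol\lambda\in\mathbb Z^X$ take the value $\lambda_j$ on level $j$. It suffices to prove:
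$$\text{there is }\Psi\in\mathbb Z_{\ge0}^E\text{ with }\partial\Psi=\boldsymbol\lambda.\tag{2}$$
Indeed, level $0$ of (2) says that each $k$-space receives exactly one colour vector. Level $j$ says that the $k$-spaces with given first $j$ colours form a $t_j$-$(n,k,\lambda_j)_q$ design.

### Linear algebra

**Lemma 4.** $\boldsymbol\lambda\in\Lambda$.

*Proof.* A *signed design* is an integer combination of $k$-spaces satisfying the design equations. By Theorem A there is a signed $t_j$-design $S_j$ of index $\lambda_j$ for each $j\ge1$.

By double counting and (1), any signed $t_{j-1}$-design $S$ of index $\lambda_{j-1}$ is a signed $t_j$-design of index $m_j\lambda_j$. It is therefore a sum of $m_j$ signed $t_j$-designs of index $\lambda_j$, namely $S-(m_j-1)S_j$ and $m_j-1$ copies of $S_j$. Start from $\mathrm{Gr}(n,k)$ and split repeatedly in this way, labelling the summands at step $j$ by $C_j$. The result is $\Phi\in\mathbb Z^E$ with $\partial\Phi=\boldsymbol\lambda$. ∎

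For $j\ge1$, a *fibre* of level $j$ is the set of vertices $(T,c,c_j)$ with $T$ and $c=(c_1,\dots,c_{j-1})$ fixed. Every $v\in\partial\mathbb R^E$ satisfies
$$[k-t_j,w_j]\sum_{c_j}v(T,c,c_j)=\sum_{T'\supset T,\ \dim T'=t_{j-1}}v(T',c),$$
as one checks on a single edge. Consequently,
$$\text{if }v\in\partial\mathbb R^E\text{ vanishes on level }j-1,\text{ it sums to zero on each fibre of level }j.\tag{3}$$

By Theorem B there is a positive integer $d=O(1)$ with the following property. If $1\le t<k$ and $T\subset U$ have dimensions $t$ and $k+t$, then there are integers $a_B=O(1)$, indexed by the $k$-spaces $B\subset U$, such that
$$\sum_{B\supset T'}a_B=d\cdot 1_{T'=T}\qquad\text{for every $t$-space }T'\subset U.\tag{4}$$

### Counting

Put $D=m_1\cdots m_r=\Theta(N^{k-t_r})$. Since $m_1\cdots m_j=[n-t_j,k-t_j]/\lambda_j$, each vertex $x$ lies in exactly $\boldsymbol\lambda(x)D$ edges.

Let $R\subseteq Z$ be small boxes, with $R$ also a sub-box of $\Omega$. An *extension* is an embedding $Z\to\Omega$ that is the identity on $R$. Choosing basis vectors and colours one at a time shows that there are $\Theta(N^{\operatorname{rk}Z-\operatorname{rk}R})$ extensions. Hence a face $\sigma$ lies in $\Theta(N^{k-\operatorname{rk}\sigma})$ vertices. Also, two distinct vertices lie in $O(D/N)$ common edges, because their sum has rank greater than $k$.

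Let $\phi$ be a uniformly random extension, and let $y\subseteq Z$. Then $\phi(y)\cap R=y\cap R$, and the restriction of $\phi$ to $R+y$ is uniform. So for any $z\subseteq\Omega$,
$$\Pr(\phi(y)=z)=O\big(N^{\operatorname{rk}(y\cap R)-\operatorname{rk}y}\big).\tag{5}$$
Applying this to one-dimensional spaces and single colours gives, for any small $G\subseteq\Omega$,
$$\Pr(\phi(Z)\cap G\not\subseteq R)=O(1/N).\tag{6}$$

A multiset $F$ of vertices is *$\theta$-bounded* if each face $\sigma$ lies in at most $\theta N^{k-\operatorname{rk}\sigma}$ of its members. For such $F$ and any vertex $y$ of $Z$ not contained in $R$, (5) gives
$$\Pr(\phi(y)\in F)=O(\theta).\tag{7}$$

Finally, set
$$\varepsilon=\frac1{1000kh^3},\qquad a=\lceil\varepsilon n\rceil,\qquad p=q^{-a}=\Theta(N^{-\varepsilon}).$$
A multiset of vertices is *light* if it is $n^{O(1)}p$-bounded and its multiplicities are $n^{O(1)}$. A multiset of edges is light if the multiset of its vertices is light. Note that $n^{O(1)}p=o(1)$. Our construction has boundedly many rounds, so these exponents remain bounded. There are $e^{O(n)}$ faces and vertices, so failure probabilities $e^{-\Omega(n^2)}$ survive union bounds over them.

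## 3. Disjoint extensions

A *task* consists of:

- small boxes $R\subseteq Z$, where the *root* $R$ is a sub-box of $\Omega$;
- a set of vertices of $R$, called *anchors*;
- a set of *new vertices* $y\in X(Z)\setminus X(R)$, such that each $y\cap R$ is contained in an anchor;
- a set of *allowed* extensions, by default all of them.

The simplest task is *choosing an edge through $x$*. Its root and only anchor is $x$, and the other vertices of the edge are new.

**Lemma 5.** *Let $\theta\ge N^{-1/2}$ and $\theta=o(\eta^2)$. Consider a list of tasks, in each of which at least a proportion $\eta$ of the extensions is allowed. Suppose that the multiset of all anchors is $\theta$-bounded, and let $F\subseteq X$ be $\theta$-bounded. Then one can choose an allowed extension for each task so that the images of all new vertices are distinct, avoid $F$, and form an $O(\theta/\eta)$-bounded set.*

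*Proof.* Fix a face $\sigma$, and first consider a uniformly random extension $\phi$ for each task. Suppose $\sigma\subseteq\phi(y)$ for a new vertex $y$. Then $\tau=\sigma\cap R$ lies in $y\cap R$, and hence in an anchor. By (5), applied to the $O(1)$ sub-boxes of $y$, the event $\sigma\subseteq\phi(y)$ has probability $O(N^{\operatorname{rk}\tau-\operatorname{rk}\sigma})$.

There are $O(1)$ faces $\tau\subseteq\sigma$, and each lies in an anchor of at most $\theta N^{k-\operatorname{rk}\tau}$ tasks. So the expected total number of new vertices whose image contains $\sigma$ is at most $C\theta N^{k-\operatorname{rk}\sigma}$, for a constant $C\ge1$.

Now process the tasks in order. Choose uniformly among the allowed extensions whose new vertices avoid $F$ and all earlier new vertices. Stop if the set of new vertices ceases to be $(4C\theta/\eta)$-bounded.

Before stopping, (7) shows that the avoidance requirement excludes a proportion $O(\theta/\eta)\le\eta/2$ of all extensions. So a choice exists, and each extension has conditional probability at most $2/\eta$ times its uniform probability.

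The number of chosen new vertices containing $\sigma$ thus has increments $O(1)$, whose conditional expectations sum to at most $\mu=(2C\theta/\eta)N^{k-\operatorname{rk}\sigma}$. Here $\mu\ge N^{1/2}$. By the Chernoff bound for adapted sums, this number exceeds $2\mu$ with probability $e^{-\Omega(\mu)}$. With high probability, therefore, the process never stops. ∎

In particular, if the anchors and $F$ are light and $\eta=1/2$, then the new vertices form a light set. We use this case everywhere except in Section 7.

## 4. The reserve and its lattice

**Proposition 6.** *There are a light set $Y\subseteq X$ and a light set $Q^*\subseteq E$ with the following properties.*

1. *For every $x\in X$, a proportion $\Omega(p^{2kh})$ of the edges $e$ through $x$ satisfy $e-x\subseteq Y$.*
2. *Every $v\in\Lambda$ supported on $Y$ with $\|v\|\le1$ equals $\partial\Phi$ for some $\Phi\in\mathbb Z^{Q^*}$ with $\|\Phi\|\le n^{O(1)}$.*

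The proof occupies this section.

### 4.1. Cells

Choose $s=\lceil n^2p^{1-k}\rceil$ independent random boxes $K_1,\dots,K_s\subseteq\Omega$, called *cells*. The space of $K_i$ is the kernel of a uniformly random linear map $\psi_i:V\to\mathbb F_q^a$. Each colour of kind $j$ is included independently with probability $p^{w_j}$. A given box $\sigma$ then lies in $K_i$ with probability exactly $p^{\operatorname{rk}\sigma}$.

With high probability the following hold.

**(C1)** Each face $\sigma$ lies in at least $h$ and at most $2sp^{\operatorname{rk}\sigma}$ cells. Each vertex lies in at most $n^2$ cells.

**(C2)** For any $u\le h(h+1)$ distinct cells, the combined map $(\psi_i):V\to(\mathbb F_q^a)^u$ is onto, and the cells share $\Theta(p^{uw_j}m_j)$ colours of kind $j$.

Property (C1) follows from Chernoff bounds, since the mean is at least $n^2$ for a face and is $o(1)$ for a vertex. The colour counts in (C2) follow in the same way, their means being at least $N^{1/2}$. Surjectivity fails for some $u$ cells with probability at most $s^up^{-u}/N=O(n^{2u}N^{\varepsilon ku-1})=o(1)$.

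Fix such cells and put $Y=\bigcup_iX(K_i)$. A cell has $pN$ vectors and $\Theta((pN)^{w_j})$ colours of kind $j$. It therefore has $\Theta((pN)^k)$ vertices of each level, and a face $\sigma$ lies in $O((pN)^{k-\operatorname{rk}\sigma})$ of them. By (C1), $Y$ is $O(sp^k)$-bounded. As $sp^k=O(n^2p)$, the set $Y$ is light.

*Proof of Proposition 6(1).* Take an abstract edge $e\supset x$. Let $B$ be the space of $e$, and let $T_y$ be the space of its vertex $y$. By (C1), choose distinct cells $K_{i(y)}\supseteq y\cap x$ for $y\in e-x$.

Extend the identity on $T_x$ to a uniformly random linear map $\phi:B\to V$. By (C2), the maps $\psi_{i(y)}\phi$ are independent uniform extensions of the maps $\psi_{i(y)}|_{T_x}$. Since $\psi_{i(y)}$ vanishes on $T_x\cap T_y$, at least one of its at most $p^{-k}$ extensions vanishes on $T_y$. So with probability at least $p^{kh}-O(1/N)$, the map $\phi$ is injective and sends each $T_y$ into $\ker\psi_{i(y)}$.

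Choose the colours not specified by $x$ uniformly and independently. By (C2), they lie in all the cells $K_{i(y)}$ with probability $\Omega(p^{kh})$. When both events occur, every $y\in e-x$ is mapped into $Y$. ∎

### 4.2. The lattice of the reserve

**Lemma 7.** $\Lambda\cap\mathbb Z^Y=\sum_i\Lambda(K_i)$.

*Proof.* The inclusion $\supseteq$ is clear. For the converse, we first treat $v=\partial\Phi\in\mathbb Z^Y$, where $\Phi\in\mathbb Z^E$ is supported on at most $h+1$ edges.

Let $Z$ be the sum of these edges, and let $U$ be its space. After relabelling, every vertex in the support of $v$ lies in one of $K_1,\dots,K_u$, where $u\le h(h+1)$. We construct embeddings $\phi_I:Z\to\Omega$, for $I\subseteq\{1,\dots,u\}$, such that
$$\phi_\emptyset=\mathrm{id},\qquad \phi_I(Z)\subseteq K_i\ \ (i\in I),\qquad \phi_{I\cup\{i\}}=\phi_I\text{ on }Z\cap K_i\ \ (i\notin I).\tag{8}$$

By (C2), there are linear maps $\alpha_i:\mathbb F_q^a\to V$ with $\psi_i\alpha_i=\mathrm{id}$ and $\psi_l\alpha_i=0$ for all other $l\le u$. The space $W_0=\bigcap_{i\le u}\ker\psi_i$ has dimension at least $n/2$, while $U'=U+\sum_i\alpha_i\psi_i(U)$ has bounded dimension. So we can choose injective linear maps $\beta_i:\psi_i(U)\to W_0$ whose images, together with $U'$, form a direct sum. For $z\in U$ define
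$$\phi_I(z)=z+\sum_{i\in I}(\beta_i-\alpha_i)\psi_i(z).$$
If $\phi_I(z)=0$, directness gives $\psi_i(z)=0$ for all $i\in I$, and then $z=0$. Thus $\phi_I$ is injective. Also $\psi_i\phi_I=0$ for $i\in I$, and the $i$th summand vanishes on $U\cap\ker\psi_i$.

For the colours $c$ of $Z$, use (C2) to choose distinct colours $c^*$ of the same kinds, outside $Z$ and common to $K_1,\dots,K_u$. Put $\phi_I(c)=c$ if $c$ belongs to every $K_i$ with $i\in I$, and put $\phi_I(c)=c^*$ otherwise. Now (8) holds.

If a vertex $x$ lies in $Z\cap K_i$, pairing $I$ with $I\cup\{i\}$ gives $\sum_I(-1)^{|I|}\phi_I(x)=0$ in $\mathbb Z^X$. This applies to every vertex in the support of $v$. Therefore
$$v=\sum_{I\ne\emptyset}(-1)^{|I|+1}\partial(\phi_I\Phi),$$
and each summand belongs to the lattice of a cell.

For the general case, use Proposition 6(1) to fix, for each $x\notin Y$, an edge $e_x$ through $x$ with $e_x-x\subseteq Y$. Define a homomorphism $\rho:\mathbb Z^X\to\mathbb Z^Y$ by $\rho(x)=x$ for $x\in Y$ and $\rho(x)=x-\partial e_x$ otherwise. For any edge $e$,
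$$\rho(\partial e)=\partial\Big(e-\sum_{x\in X(e)\setminus Y}e_x\Big),$$
which lies in $\sum_i\Lambda(K_i)$ by the first case. Every $v\in\Lambda\cap\mathbb Z^Y$ equals $\rho(v)$, and so is an integer combination of these elements. ∎

### 4.3. Generators modulo a constant

Put $d_*=d^{r+1}$.

**Lemma 8.** *Each cell $K$ has a set of edges that generates $\Gamma=\Lambda(K)/d_*\Lambda(K)$ and covers each vertex $O(n^2)$ times.*

*Proof.* Since $|\Gamma|\le d_*^{|X(K)|}$, we can choose an integer $g=\Theta((pN)^k)$ with $g\ge\log_2|\Gamma|$. Some $g$ edges $e_1,\dots,e_g$ generate $\Gamma$, because each new generator at least doubles a subgroup.

For any automorphism $\pi$ of the box $K$, the edges $\pi e_i$ also generate $\Gamma$. Hence every subgroup $G\le\Gamma$ satisfies
$$|\Gamma/G|\le\prod_{i=1}^g\big|(G+\langle\partial\pi e_i\rangle)/G\big|.$$
The automorphisms of $K$ are transitive on its edges. Take logarithms and average over $\pi$. It follows that adjoining a uniformly random edge to $G$ reduces $\log_2|\Gamma/G|$ by at least a $1/g$ fraction in expectation.

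Thus $n^2g$ independent random edges fail to generate $\Gamma$ with probability at most $g(1-1/g)^{n^2g}=o(1)$. By symmetry each vertex lies in an $O((pN)^{-k})$ proportion of the edges of $K$. So with high probability every vertex is covered $O(n^2)$ times. ∎

Let $Q'$ be the union of these sets over all cells. Its vertices lie in $Y$, and by (C1) each is covered $O(n^4)$ times. So $Q'$ is light.

### 4.4. Multiples of $d_*$

**Lemma 9.** *There is a light set $Q''$ of edges such that every $v\in\Lambda\cap\mathbb Z^Y$ satisfies $d_*v=\partial\Phi$ for some $\Phi\in\mathbb Z^{Q''}$ with $\|\Phi\|\le n^{O(1)}\|v\|$.*

*Proof.* We clear one level at a time.

*Claim.* Let $0\le j\le r$ and let $Y_j\subseteq X$ be light. There is a light set $Q_j$ of edges with the following property. If $v\in\Lambda\cap\mathbb Z^{Y_j}$ vanishes on the levels $<j$, then $dv-\partial\Phi$ vanishes on the levels $\le j$ for some $\Phi\in\mathbb Z^{Q_j}$ with $\|\Phi\|\le n^{O(1)}\|v\|$.

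Given the claim, take $Y_0=Y$ and $Y_{j+1}=Y_j\cup X(Q_j)$. The residual $dv-\partial\Phi$ lies in $\Lambda\cap\mathbb Z^{Y_{j+1}}$ and has norm at most $n^{O(1)}\|v\|$. After $r+1$ steps it is zero, so $Q''=\bigcup_jQ_j$ works.

For $j=0$, use Lemma 5 to choose an edge $e_x$ through each $x\in Y_0$ of level $0$. Take $\Phi=d\sum_xv(x)e_x$.

Now let $j\ge1$. Identify each nonempty intersection of $Y_j$ with a fibre of level $j$ with a cyclic group $\mathbb Z/m$. Draw the arcs $z\to z+2^i$ for $1\le2^i<m$. All degrees are $O(n)$.

For $S\subseteq\mathbb Z/m$ and any shift $b$, the binary expansion of $b$ shows that at least $|(S+b)\setminus S|$ arcs leave $S$. Averaging over $b$, the number of arcs leaving $S$ is at least
$$|S|(m-|S|)/m\ge\tfrac12\min(|S|,m-|S|).$$
By (3), $v$ sums to zero on $\mathbb Z/m$, so $|\sum_{z\in S}v(z)|\le\|v\|\min(|S|,m-|S|)$. The max-flow min-cut theorem now gives integers $0\le\kappa_{xx'}\le2\|v\|$ on the arcs such that the level-$j$ part of $v$ is $\sum\kappa_{xx'}(x-x')$.

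For each arc $xx'$, form a task with root $x+x'$ and anchors $x,x'$. Its box $Z$ is obtained by enlarging the common space $T$ of $x,x'$ to dimension $k+t_j$, and adding one colour of each kind $>j$. All vertices of $Z$ except $x,x'$ are new. A vertex has at most one colour of kind $j$, so it meets the root inside $x$ or inside $x'$, as a task requires.

Embed these boxes by Lemma 5, and let $Q_j$ consist of all edges of their images. This set is light and does not depend on $v$.

The box for $xx'$ has two full colour vectors $c,c'$, corresponding to $x,x'$ and differing only in kind $j$. By (4), the boundary of
$$\Phi_{xx'}=\sum_Ba_B\big((B,c)-(B,c')\big)$$
is zero on the levels $<j$ and is $d(x-x')$ on level $j$. Take $\Phi=\sum\kappa_{xx'}\Phi_{xx'}$. ∎

*Proof of Proposition 6(2).* Put $Q^*=Q'\cup Q''$. By Lemmas 7 and 8, we can write $v=\partial\Phi'+d_*v'$ with $\Phi'\in\{0,\dots,d_*-1\}^{Q'}$ and $v'\in\Lambda\cap\mathbb Z^Y$. Then $\|v'\|=O(n^4)$. Apply Lemma 9 to $v'$. ∎

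## 5. The absorber

### 5.1. Exchanges and hinges

**Lemma 10** (exchange). *For any edge $e$ there are a small box $Z\supseteq e$, a set $P\subseteq X(Z)\setminus X(e)$, and two matchings $M^+,M^-$ in $Z$, each covering exactly $P\cup X(e)$, with the following properties. We have $e\in M^+$, and for each $x\in X(e)$ the edge $f_x\in M^-$ through $x$ satisfies $f_x\cap e=x$ as boxes.*

*Proof.* Let $B$ be the space of $e$, and let $\mathbb L$ be an extension field of $\mathbb F_q$ of large constant size. Put
$$Z=(B\oplus\mathbb L;\ \mathbb L^{w_1},\dots,\mathbb L^{w_r}),\qquad \mathcal A=\operatorname{Hom}_{\mathbb F_q}(B,\mathbb L)\oplus\bigoplus_j\mathbb L^{w_j}.$$
Each $\gamma=(\alpha,c_1,\dots,c_r)\in\mathcal A$ defines an edge $e(\gamma)=(\operatorname{graph}\alpha,c_1,\dots,c_r)$ of $Z$. Identify $e$ with $e(0)$.

For a sub-box $\sigma\subseteq e$, let $\pi_\sigma(\gamma)$ record the restriction of $\alpha$ to the space of $\sigma$, together with those $c_j$ whose kind occurs in $\sigma$. This is an $\mathbb L$-linear map onto a space of dimension $\operatorname{rk}\sigma$. Moreover, $\sigma\subseteq e(\gamma)$ if and only if $\pi_\sigma(\gamma)=0$.

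We have $\dim_{\mathbb L}\mathcal A\ge k+1$. Choose a $(k+1)$-dimensional $\mathbb L$-subspace $\mathcal H'$ on which every $\pi_\sigma$ has rank $\min(k+1,\operatorname{rk}\sigma)$. This is possible for large $\mathbb L$: it suffices that boundedly many nonzero minors, which are polynomials of bounded degree in the spanning vectors, do not vanish.

For $x\in X(e)$, the kernel of $\pi_x$ on $\mathcal H'$ is a line. Choose a hyperplane $\mathcal H\subset\mathcal H'$ containing none of these $h$ lines, and choose $\gamma_0\in\mathcal H'\setminus\mathcal H$. Put
$$M^+=\{e(\gamma):\gamma\in\mathcal H\},\qquad M^-=\{e(\gamma):\gamma\in\gamma_0+\mathcal H\}.$$
A vertex of $e(\gamma)$ determines, and is determined by, a pair $(x,\pi_x(\gamma))$ with $x\in X(e)$. Each $\pi_x$ maps both $\mathcal H$ and $\gamma_0+\mathcal H$ bijectively onto its target. So $M^+$ and $M^-$ are matchings covering the same vertices. Let $P$ consist of those outside $X(e)$.

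Finally, let $f_x=e(\gamma)$ and $\sigma=f_x\cap e\supseteq x$. If $\sigma\ne x$, then $\operatorname{rk}\sigma\ge k+1$, so $\pi_\sigma$ is injective on $\mathcal H'$. This forces $\gamma=0$, contrary to $\gamma\notin\mathcal H$. ∎

An exchange is a task with root $e$, anchors $X(e)$ and new vertices $P$. Indeed, a vertex of level $j$ meets $e$ inside a vertex of $e$ of level $j$. The two matchings show that
$$P\quad\text{and}\quad P\setminus\bigcup_{x\in X(e)}(f_x-x)\quad\text{are both tileable.}\tag{9}$$

**Lemma 11** (hinge). *Let $e,e'$ be edges whose intersection as boxes is a vertex $x$. There is a task with root $e+e'$, anchors $X(e)\cup X(e')$, and a set $H$ of new vertices, such that $H\cup(e-x)$ and $H\cup(e'-x)$ are both tileable. In the tiling of the second set, the edge $z_y$ through each $y\in e'-x$ satisfies $z_y\cap(e+e')=y$.*

*Proof.* Take exchanges $(Z,P,M^\pm)$ at $e$ and $(Z',P',M'^\pm)$ at $e'$. Glue $Z$ to $Z'$ along an isomorphism $f_x\to f'_x$ fixing $x$, using the amalgamated direct sum of the spaces and the amalgamated unions of the colour sets. Call the common edge $f$. Then $Z\cap Z'=f$ and $P\cap P'=f-x$.

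We have $e\cap Z'=e\cap f=x$, and likewise $e'\cap Z=x$. So $e\cap e'=x$ in the glued box, and we may identify its sub-box $e+e'$ with the given root. The modular law gives $(e+e')\cap Z=e$ and $(e+e')\cap Z'=e'$. Hence $H=P\cup P'$ is a valid set of new vertices.

The matching $(M^-\setminus\{f\})\cup(M'^+\setminus\{e'\})$ tiles $H\cup(e-x)$. Symmetrically, $(M'^-\setminus\{f\})\cup(M^+\setminus\{e\})$ tiles $H\cup(e'-x)$. In the latter, $z_y=f'_y$, which meets $e+e'$ in $f'_y\cap e'=y$. ∎

### 5.2. From signed solutions to tilings

**Lemma 12.** *Let $Q$ be a light multiset of edges. There is a light set $A\subseteq X\setminus X(Q)$ such that $A\cup L$ is tileable whenever $1_L=\partial\Phi$ for some assignment $\Phi$ of values in $\{-1,0,1\}$ to the members of $Q$.*

*Proof.* Let $\deg(x)$ be the number of members of $Q$ through $x$. We apply Lemma 5 in five rounds, each time forbidding $X(Q)$ and all earlier new vertices.

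1. For each member $e$ of $Q$, embed two exchanges rooted at $e$. Call their edges $f_x$ the *sockets at $x$*.
2. For each $x\in X(Q)$, choose $\deg(x)$ edges $g$ through $x$, called the *plugs at $x$*. Require $g\cap f=x$ for every socket $f$ at $x$.
3. For each plug $g$ at $x$ and each $y\in g-x$, choose an edge $g_y$ through $y$. Put $I(g)=\bigcup_y(g_y-y)$.
4. For each socket $f$ and plug $g$ at the same $x$, embed a hinge on $(f,g)$, with new vertex set $H(f,g)$. Require that its edges $z_y$ satisfy $z_y\cap g_y=y$ for $y\in g-x$.
5. For each such $f,g,y$, embed a hinge on $(z_y,g_y)$, with new vertex set $H(f,g,y)$.

By (6) and Lemma 11, the requirements in rounds 2 and 4 exclude a proportion at most $n^{O(1)}/N$ of the extensions. In every round, the anchors lie in $X(Q)$ or among the earlier new vertices, and each is used $n^{O(1)}$ times. So the anchors are light, and Lemma 5 applies. Let $A$ be the set of new vertices from rounds 1, 3, 4 and 5. It is light.

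Put $J(f,g)=H(f,g)\cup\bigcup_yH(f,g,y)$. We claim that
$$J(f,g)\quad\text{and}\quad J(f,g)\cup(f-x)\cup I(g)\quad\text{are both tileable.}\tag{10}$$
For the first set, delete the edges $z_y$ from the tiling of $H(f,g)\cup(g-x)$. What remains tiles $H(f,g)\setminus\bigcup_y(z_y-y)$. Add the tilings of the sets $H(f,g,y)\cup(z_y-y)$. For the second set, tile $H(f,g)\cup(f-x)$ and each $H(f,g,y)\cup(g_y-y)$.

The set $A$ is the disjoint union of the sets $P$ of the exchanges from round 1, the sets $I(g)$, and the sets $J(f,g)$.

Given $\Phi$, declare $1+\Phi(e)$ of the two exchanges at each member $e$ to be *active*, together with their sockets. By (9), we can tile all the sets $P$, except for the parts $f-x$ belonging to active sockets.

At $x\in X(Q)$ there are exactly $\deg(x)+1_L(x)$ active sockets. If $x\in L$, use one of them as a tile. Pair the remaining $\deg(x)$ active sockets with the plugs at $x$. Use the second tiling in (10) for these pairs $(f,g)$, and the first for all other pairs. Every vertex of $A\cup L$ is now covered exactly once, and no other vertex is covered. ∎

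**Proposition 13.** *There is a light tileable set $F\supseteq Y$ such that $F\setminus S$ is tileable for every $S\subseteq Y$ with $1_S\in\Lambda$.*

*Proof.* By Lemma 5, choose an edge through each $x\in Y$, with all the other vertices distinct and outside $Y$. These edges form a light matching $M_0$. Let $Q$ consist of $M_0$ and $n^C$ copies of each edge of $Q^*$, where $n^C$ bounds the coefficients in Proposition 6(2). Take $A$ from Lemma 12, and put $F=A\cup X(M_0)$.

For $S$ as stated, Proposition 6(2) gives $1_S=\partial\Phi$. Then $L=X(M_0)\setminus S$ satisfies $1_L=\partial(1_{M_0}-\Phi)$. Distributing each coefficient of $\Phi$ over the copies of its edge gives values in $\{-1,0,1\}$. So $A\cup L=F\setminus S$ is tileable. The case $S=\emptyset$ shows that $F$ is tileable. ∎

## 6. A fractional solution

**Lemma 14.** *Every $v\in\partial\mathbb R^E$ equals $\partial\Phi$ for some $\Phi\in\mathbb R^E$ with $\|\Phi\|=O(\|v\|/D)$.*

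*Proof.* Let $j\ge1$ and $t=t_j$. For a $t$-space $T\subset V$, average the combination $d^{-1}\sum_Ba_BB$ from (4) over all embeddings $U\to V$ fixing $T$. Extending linearly gives a map $\mathcal R_j:\mathbb R^{\mathrm{Gr}(n,t)}\to\mathbb R^{\mathrm{Gr}(n,k)}$ with
$$\sum_{B\supseteq T}(\mathcal R_ju)(B)=u(T)\qquad\text{for all }u\text{ and }T.$$
Fix $B$. There are $O(N^{t-i})$ spaces $T$ with $\dim(T\cap B)=i$, and by (5) each contributes $O(N^{i-k}\|u\|)$ at $B$. Hence $\|\mathcal R_ju\|=O(N^{t_j-k}\|u\|)$. For $j=0$, the identity map $\mathcal R_0$ has the same properties.

Suppose $v\in\partial\mathbb R^E$ vanishes on the levels $<j$. Put
$$\Phi_j(B,c_1,\dots,c_r)=\frac{\big(\mathcal R_j\,v(\,\cdot\,,c_1,\dots,c_j)\big)(B)}{m_{j+1}\cdots m_r}.$$
Then $\|\Phi_j\|=O(\|v\|/D)$, and so $\|\partial\Phi_j\|=O(\|v\|)$. On level $j$ we have $\partial\Phi_j=v$. On the levels $<j$ we have $\partial\Phi_j=0$, because $\sum_{c_j}\Phi_j=0$ by (3) and linearity. Subtract these boundaries successively for $j=0,\dots,r$. ∎

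**Lemma 15.** *There is $\mu\in\mathbb R_{\ge0}^E$ with $\partial\mu=\boldsymbol\lambda-1_F$ and $\|\mu\|=O(1/D)$.*

*Proof.* The set $F$ is $\theta$-bounded for some $\theta=o(1)$. By (7), for any vertex $x$, only $O(\theta D)$ edges through $x$ contain a vertex of $F\setminus\{x\}$.

Define $\mu_0$ as follows. Give weight $1/D$ to each edge avoiding $F$. For each $x\in F$, spread weight $\boldsymbol\lambda(x)-1$ evenly over the $\Theta(D)$ edges whose only vertex in $F$ is $x$. Give all other edges weight zero. Then $v_0=\boldsymbol\lambda-1_F-\partial\mu_0$ vanishes on $F$ and has norm $O(\theta)$. It lies in $\partial\mathbb R^E$, by Lemma 4 and because $F$ is tileable.

Given $v_i$, take $\Phi_i$ from Lemma 14. Let $\Phi_i'$ be its restriction to the edges avoiding $F$, and put $v_{i+1}=v_i-\partial\Phi_i'$. This again lies in $\partial\mathbb R^E$ and vanishes on $F$. At $x\notin F$, its value is $\partial(\Phi_i-\Phi_i')(x)=O(\theta\|v_i\|)$. Hence $\|v_{i+1}\|\le\|v_i\|/2$.

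So $\mu=\mu_0+\sum_i\Phi_i'$ has the required boundary. The total correction has norm $O(\theta/D)$ and is supported where $\mu_0=1/D$. Thus $\mu\ge0$. ∎

## 7. Proof of Theorem 1

We construct $\Psi$ in (2) in three steps.

**Approximate cover.** Replace each vertex $x$ by $u(x)=\boldsymbol\lambda(x)-1_F(x)$ clones. If $\mu(e)>0$, then every vertex of $e$ has a clone. Replace each such $e$ by all its $\prod_{x\in X(e)}u(x)$ lifts to the clones, sharing the weight $\mu(e)$ equally among them. Each clone has weighted degree $1$, and each pair of clones has weighted codegree $O(1/N)$.

Keep each lifted edge independently with probability $N^{1/2}$ times its weight. This is at most $1$, since $D=\Omega(N)$. By Chernoff bounds, some outcome is an $h$-uniform hypergraph $G$ with all degrees $N^{1/2}\pm N^{1/3}$ and all codegrees at most $N^{1/4}$.

For a face $\sigma$, let $X_\sigma$ be the set of clones of vertices containing $\sigma$. Since $F$ is light, $|X_\sigma|=\Theta(N^{k-\operatorname{rk}\sigma})=\Omega(N)$. Put $\omega_\sigma(e)=|e\cap X_\sigma|$ for $e\in E(G)$, and put $\Delta=N^{1/2}+N^{1/3}$. Then
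$$\omega_\sigma(E(G))\ge(N^{1/2}-N^{1/3})\,|X_\sigma|\ge h\Delta^{3/2}.$$
There are only $N^{O(1)}$ edges and faces, so Theorem C applies. It gives a matching covering all but a proportion $O(N^{-1/(200h^2)})$ of every $X_\sigma$. Projecting to $E$, we obtain $\Psi_1\in\mathbb Z_{\ge0}^E$ with
$$\partial\Psi_1=\boldsymbol\lambda-1_F-\nu,$$
where $\nu\ge0$ is a $\theta$-bounded multiset of vertices and $\theta=\Theta(N^{-1/(200h^2)})$.

**Covering the remainder.** For each member $x$ of $\nu$, consider the task of choosing an edge $e$ through $x$, allowing only edges with $e-x\subseteq Y$. By Proposition 6(1), we may take $\eta=\Theta(p^{2kh})$. Then $\eta^2=\Theta(N^{-1/(250h^2)})$, so $\theta=o(\eta^2)$.

Lemma 5, with no forbidden vertices, chooses these edges with all new vertices distinct. Their sum $\Psi_2$ satisfies $\partial\Psi_2=\nu+1_S$ for a set $S\subseteq Y$.

**Absorption.** We have
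$$1_S=\partial(\Psi_1+\Psi_2)-\boldsymbol\lambda+1_F.$$
This lies in $\Lambda$, by Lemma 4 and because $F$ is tileable. Proposition 13 therefore gives a matching $\Psi_3$ with $\partial\Psi_3=1_F-1_S$. Then $\Psi=\Psi_1+\Psi_2+\Psi_3$ is a nonnegative integer vector with $\partial\Psi=\boldsymbol\lambda$. This proves (2), and hence Theorem 1. ∎

## References

1. M. Braun and A. Wassermann, *$q$-Steiner systems do exist*, arXiv:1211.2758.
2. M. Braun, T. Etzion, P. R. J. Östergård, A. Vardy and A. Wassermann, *Existence of $q$-analogs of Steiner systems*, Forum Math. Pi 4 (2016), e7.
3. P. Keevash, A. Sah and M. Sawhney, *The existence of subspace designs*, arXiv:2212.00870.
4. Zs. Baranyai, *On the factorization of the complete uniform hypergraph*, in Infinite and Finite Sets, North-Holland, 1975.
5. P. Keevash, *The existence of designs II*, arXiv:1802.05900.
6. M. Kiermaier, R. Laue and A. Wassermann, *A new series of large sets of subspace designs over the binary field*, arXiv:1603.06976.
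7. A. Beutelspacher, *On parallelisms in finite projective spaces*, Geom. Dedicata 3 (1974).
8. R. D. Baker, *Partitioning the planes of $AG_{2m}(2)$ into 2-designs*, Discrete Math. 15 (1976).
9. L. Xu and T. Feng, *The chromatic index of finite projective spaces*, J. Combin. Des. 31 (2023).
10. M. Braun, M. Kiermaier, A. Kohnert and R. Laue, *Large sets of subspace designs*, J. Combin. Theory Ser. A 147 (2017), 155–185.
11. M. Delcourt and L. Postle, *Refined absorption: a new proof of the existence conjecture*, preprint, 2024.
12. P. Keevash, *A short proof of the existence of designs*, arXiv:2411.18291.
13. M. Delcourt, T. Kelly and L. Postle, *A short proof of the existence of $K_q^r$ absorbers*, preprint, 2024.
14. S. Glock, D. Kühn, A. Lo and D. Osthus, *The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$*, Mem. Amer. Math. Soc. 284 (2023).
15. J. E. Graver and W. B. Jurkat, *The module structure of integral designs*, J. Combin. Theory Ser. A 15 (1973).
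16. D. K. Ray-Chaudhuri and N. M. Singhi, *$q$-Analogues of $t$-designs and their existence*, Linear Algebra Appl. 114/115 (1989).
17. W. M. Kantor, *On incidence matrices of finite projective and affine spaces*, Math. Z. 124 (1972).
18. S. Ehard, S. Glock and F. Joos, *Pseudorandom hypergraph matchings*, arXiv:1907.09946.
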